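\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[letterpaper,margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Hn}{\mathcal H}
\newcommand{\M}{\mathcal M}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Div}{div}
\title{Regularity of mean convex anisotropic flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a regularity theorem for mean convex anisotropic mean curvature
flow that holds through all singularities. Given $n\geq2$, a smooth even
uniformly elliptic integrand $\Phi$ on $\R^{n+1}$, and a smooth even
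mobility, there is an exponent $\beta$ such that the level set flow of any
bounded smooth strictly $\Phi$-mean convex domain satisfies
$|A|\leq CH^\beta$. The arrival time is $C^{1,\alpha}$, and the flow is
singular exactly at its critical points. At almost every time the singular
set has Hausdorff dimension at most $n-2$. The integrand may be arbitrarily
far from Euclidean area.
\end{abstract}

\maketitle

\section{Introduction}

The regularity problem for mean convex flow asks how singular a closed
hypersurface in $\R^{n+1}$ can become as it moves inward by mean curvature.
For Euclidean area it was solved by White \cite{W1,W2,W3}: the singular set
has parabolic dimension at most $n-1$, and the second fundamental form is
bounded by a multiple of the mean curvature. A second approach, through
noncollapsing, is due to Sheng and Wang \cite{ShW}, Andrews \cite{An}, and
Haslhofer and Kleiner \cite{HK}. Colding and Minicozzi \cite{CM} proved that
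the arrival time is twice differentiable.

Much less is known for an anisotropic surface energy. The level set flow was
constructed by Chen, Giga, and Goto \cite{CGG}, and Chambolle and Novaga
\cite{CN} developed the variational theory of the mean convex case. However,
Huisken's monotonicity formula \cite{Hu} has no counterpart, even for
stationary surfaces \cite{Al}, and the maximum principle for $|A|/H$ breaks
down. Singular minimizing cones also appear already in $\R^4$ \cite{Mo}. To
our knowledge, for a general integrand it has remained open whether the flow
is partially regular after its first singular time, and even whether its
speed must become infinite at a singularity.

We answer both questions. Let $n\geq2$, and let
$\Phi,\Psi:\R^{n+1}\setminus\{0\}\to(0,\infty)$ be smooth, even, and
positively one-homogeneous. We assume that the integrand $\Phi$ is uniformly
elliptic:
\begin{equation}\label{ellipticity}
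D^2\Phi(\nu)[\tau,\tau]>0\qquad\text{for }|\nu|=|\tau|=1,\quad\tau\perp\nu.
\end{equation}
No convexity is required of the mobility $\Psi$. A boundary with outer unit
normal $\nu$ and second fundamental form $A=\nabla\nu$ has anisotropic mean
curvature $H=\tr(D^2\Phi(\nu)A)$, and it moves inward with speed
$V=\Psi(\nu)H$. Let $\Omega$ be a bounded smooth domain with $H>0$ on
$\partial\Omega$. Its level set evolution consists of the sets $\{u>t\}$,
where the arrival time $u$ vanishes on $\partial\Omega$ and solves
\begin{equation}\label{arrival}
-\Psi(Du)\Div D\Phi(Du)=1
\end{equation}
in $\Omega$ in the viscosity sense.

\begin{theorem}\label{main}
There exists $\beta=\beta(n,\Phi,\Psi)\geq1$ with the following property.
For every bounded smooth domain $\Omega$ with $H>0$ on $\partial\Omega$, the
arrival time belongs to $C^{1,\alpha}(\overline\Omega)$, where
$\alpha=1/(3\beta-2)$. It is smooth outside the compact set $Z=\{Du=0\}$,
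and its level sets satisfy
\begin{equation}\label{curvature}
|A|\leq CH^\beta\qquad\text{in }\overline\Omega\setminus Z,
\end{equation}
with $C$ depending on $n,\Phi,\Psi$, and $\Omega$.
\end{theorem}

The speed is $1/|Du|$, and it is finite wherever the flow is smooth. Hence
$Z$ is precisely the singular set, and $H$ is at least a constant times
$\operatorname{dist}(\cdot,Z)^{-\alpha}$. Our second result bounds the size
of this set.

\begin{theorem}\label{size}
In the setting of Theorem~\ref{main}, $Z$ has Lebesgue measure zero, and
$Z\cap\{u=t\}$ has Hausdorff dimension at most $n-2$ for almost every $t$.
\end{theorem}

For comparison, Schoen, Simon, and Almgren \cite{SSA} showed that the
singular set of a $\Phi$-minimizing hypersurface is $\Hn^{n-2}$-null. Related
recent work treats varifolds with bounded anisotropic first variation
\cite{DFT} and elliptic regularization of the anisotropic flow \cite{ADMS}.
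We do not use those results. In particular, no upper bound on $H$ is assumed
here.

Our starting point is the growth gap of Yang \cite{Ya} for entire anisotropic
minimal graphs. In that proof, reciprocals of the vertical Jacobi field are
normalized so that their upper bounds tend to one. An estimate for
truncations, whose constant does not depend on the level, shows that the limit
equals one on a set of positive measure. The curvature term in the Jacobi
equation then yields a planar component, and wall rigidity turns it into a
plane. We apply this scheme to the Jacobi field generated by translation in
time. That field is the speed, and its reciprocal is $|Du|$.

Three difficulties arise because time slices are minimizing from one side
only. First, a limit of flows comes with no bound on its singular set. We
obtain one from the Jacobi field itself: high powers of the normalized
reciprocal produce a subcaloric function that equals $-\infty$ at the singular
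points of the planar component. Second, the wall results of \cite{DPM,Ya} do
not apply, so we prove a parabolic substitute. Third, a second sheet may run
parallel to the first. We exclude this by a maximum principle for a function
of two points.

Several standard ideas also enter. One-sided minimization is due to White
\cite{W1}, and elliptic regularization to Evans and Spruck \cite{ES}. Our
flatness lemma follows the method of Savin \cite{Sa} and its parabolic version
by Wang \cite{Wa}. The vector field in the wall lemma is of the type used by
Solomon and White \cite{SW}. The two-point argument is modeled on Andrews
\cite{An}, with the square-root coupling familiar from Ishii and Lions
\cite{IL}.

Section~\ref{sec-estimates} contains the basic estimates for smooth flows. In
Section~\ref{sec-planar} we separate a planar component from the rest of a
limit, and in Section~\ref{sec-maximum} we prove the compactness statement.
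Theorems~\ref{main} and~\ref{size} are proved in Sections~\ref{sec-curvature}
and~\ref{sec-size}.

\section{Variational and parabolic estimates}\label{sec-estimates}

In this section we prove area bounds and a flatness criterion for smooth
flows, and define the regularity scale. Unless stated otherwise, constants
depend only on $n,\Phi,\Psi$. They are unchanged by rotations, so coordinates
may be chosen freely. We write $x=(x',x_{n+1})$, $e=e_{n+1}$, and
$\Pi=e^\perp$, and denote balls in $\Pi$ by $B'_R$. For $X=(x,t)$, the set
$P_R(X)=B_R(x)\times(t-R^2,t+R^2)$ is a ball for the parabolic distance.

A \emph{smooth flow} in an open set $W\subset\R^{n+1}$ is a smooth solution
$U$ of \eqref{arrival} in $W$ with $DU\neq0$. We put
\[
K_t=\{U\geq t\},\quad G_t=\{U<t\},\quad\Sigma_t=\{U=t\},\quad
\M=\{(x,t):U(x)=t\},
\]
and $v=|DU|=1/V$, $\nu=-DU/v$. The sets $K_t$ decrease in time. Translations
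and parabolic dilations preserve this class.

The matrix $a(\nu)=\Psi(\nu)D^2\Phi(\nu)$ is even in $\nu$, annihilates $\nu$,
and is uniformly positive on $\nu^\perp$. We have $V=\tr(aA)$. Let $\nabla$ be
the covariant derivative on $\Sigma_t$, let $\partial_t$ be the derivative
along normal trajectories, and set $\Box=\partial_t-a^{ij}\nabla_i\nabla_j$.
Then $\Box x=0$, so a smooth ambient function $g(x,t)$ satisfies
\begin{equation}\label{ambient}
\Box g=g_t-\tr\bigl(a(\nu)D^2g\bigr).
\end{equation}
In particular, where the flow is a graph $x_{n+1}=f(x',t)$,
\begin{equation}\label{graph}
f_t=\sum_{i,j\leq n}a^{ij}(\nu)f_{ij}.
\end{equation}
This equation is uniformly parabolic when $Df$ is bounded.

In an orthonormal tangent frame, put $b^k=(\partial_ka^{ij})(\nu)A_{ij}$,
$L=\Box-b\cdot\nabla$, and $Q=\tr(aA^2)$. Thus $|b|\leq C|A|$ and
$Q\geq c|A|^2$. The Codazzi equations and the formulas
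$\partial_t\nu=\nabla V$, $\partial_tA=\nabla^2V+VA^2$ give the Jacobi
identities
\begin{equation}\label{jacobi}
L\nu=Q\nu,\qquad LV=QV,\qquad\text{and hence}\qquad L\log v\leq-Q.
\end{equation}

Ellipticity and evenness imply $|p\cdot D\Phi(q)|\leq\Phi(p)$ and
\begin{equation}\label{convexity}
\Phi(\nu)-\nu\cdot D\Phi(\omega)\geq c|\nu-\omega|^2
\qquad(|\nu|=|\omega|=1).
\end{equation}
The field $D\Phi(\nu)$ is defined throughout $W$ and has divergence $H>0$.
Let $Y$ be a smooth vector field, and let $\eta\geq0$ be a Lipschitz function
whose support meets $\overline{G_t}$ in a compact subset of $W$. The
divergence theorem gives
\begin{equation}\label{calibration}
\int_{\Sigma_t}\eta\,(\Phi(\nu)+Y\cdot\nu)+\int_{G_t}\eta\,(H+\Div Y)
=-\int_{G_t}(D\Phi(\nu)+Y)\cdot D\eta.
\end{equation}
With $Y=0$ this yields
\begin{equation}\label{one-sided}
\int_{\Sigma_t}\eta+\int_{G_t}\frac\eta v\leq C\int_{G_t}|D\eta|.
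\end{equation}
Consequently, if $B_{2R}(x)\subset W$, then
\begin{equation}\label{area}
\Hn^n(\Sigma_t\cap B_R(x))+\int_{B_R(x)}v^{-1}\leq CR^n.
\end{equation}

\begin{lemma}[Contact estimates]\label{contact}
Let $U$ be a smooth flow in $W$.
\begin{enumerate}
\item[(a)] If $B_R\subset W$ and $0\in\Sigma_0$, then
$\int_{-R^2}^0\Hn^n(\Sigma_t\cap B_R)\,dt\geq cR^{n+2}$.
\item[(b)] Let $0<m\leq R$ and $\overline{B'_R}\times[0,4m]\subset W$. Suppose
that $me\in\Sigma_0$ and that $\M$ misses
$\overline{B'_R}\times\{0\}\times[-R^2,0]$. Then the set of
$(x',t)\in B'_R\times(-R^2,0]$ for which $\Sigma_t$ meets
$\{x'\}\times(0,4m]$ has measure at least $cR^{n+2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Scale to $R=2$. Take $(y,s)\in B_{1/2}\times(-2,-1)$ outside the null set
$\M$, and put $g=|x-y|^2-(t-s)$. The ball $\{g\leq0\}$ is a point at time $s$,
stays in $B_2$ up to time zero, and then contains the origin. Let $(x,t)$ be a
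point where it first meets the flow. Then $y=x+\tau\nu$ and $s=t-\tau^2$ with
$|\tau|<2$. The conditions $\nabla^2g\geq0$ and $\partial_tg\leq0$ read
\[
I+\tau A\geq0,\qquad2\tau\tr(aA)\leq1,
\]
so $|\tau A|\leq C$. The map $(x,t,\tau)\mapsto(x+\tau\nu,t-\tau^2)$ has
Jacobian $|(1-2\tau V)\det(I+\tau A)|$ with respect to $d\Hn^n\,dt\,d\tau$.
This is bounded at contact points, and the area formula proves (a).

(b) Scale to $R=1$. For $(y,s)\in B'_{1/4}\times(-\frac12,-\frac14)$ put
$p=8m(t-s-|x'-y|^2)$. The region $\{0\leq x_{n+1}\leq p\}$ is empty for $t<s$,
lies in $B'_1\times[0,4m]$ for $t\leq0$, and contains $me$ at time zero. At a
first contact with the flow we have $0<x_{n+1}=p$, and the flow is locally a
graph with
\[
Df=Dp,\qquad D^2f\geq-16mI,\qquad f_t\leq8m.
\]
By \eqref{graph}, $|D^2f|+|f_t|\leq Cm$ there. The parameters are recovered by
$y=x'+Df/(16m)$ and $s=t-f/(8m)-|x'-y|^2$. This map has Jacobian
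$(1-f_t/(8m))\det(I+D^2f/(16m))$, which is again bounded at contact points.
Each contact point is the lowest point of $\Sigma_t$ above $(x',0)$, so the
contact set projects injectively. The area formula proves (b).
\end{proof}

We call a flow \emph{$\eps$-flat} in $B_R\subset W$, in the direction $e$ and
during a given time interval, if at those times
\[
B_R\cap\{x_{n+1}<-\eps R\}\subset K_t,\qquad
B_R\cap\{x_{n+1}>\eps R\}\subset G_t.
\]

\begin{lemma}[Flatness]\label{flatness}
There is $\eps_0>0$ such that, if a smooth flow is $\eps$-flat in $B_R$ for
$|t|\leq R^2$ and $\eps\leq\eps_0$, then $|\nu-e|\leq C\eps$ on
$\M\cap P_{R/2}(0)$.
\end{lemma}

\begin{proof}
We claim that there is $\theta\in(0,1)$ with the following property. If
$0\in\Sigma_0$, $\eps$ is small, and the flow is $\eps$-flat in $B_1$ during
$[-1,0]$, then it is $\eps/2$-flat in $B_\theta$ during $[-\theta^2,0]$, in a
direction within $C\eps$ of $e$. The lemma follows by iterating the claim at
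each point of $\M\cap P_{R/2}(0)$, since the directions converge to the normal
at that point.

Consider flows as in the claim with $\eps=\eps_j\to0$. We rotate their
directions to $e$. The rotated integrands converge smoothly along a
subsequence, and we suppress their dependence on $j$. Choose
$\zeta\in C_c^\infty(B'_{3/4};[0,1])$ equal to one on $B'_{1/2}$, and apply
\eqref{calibration} in $B_1$ with
\[
Y=D\Phi(-e),\qquad\eta=g_+,\qquad g=2\eps(2\zeta(x')-1)-x_{n+1}.
\]
The integrand on the right is at most
$\Phi(Dg)-D\Phi(-e)\cdot Dg\leq C\eps^2$, and it is supported in a set of
volume $C\eps$. Since $g\geq\eps$ on $\Sigma_t$ over $B'_{1/2}$,
\eqref{convexity} gives
\begin{equation}\label{excess}
\int_{\Sigma_t\cap B_1\cap\{|x'|<1/2\}}|\nu-e|^2\leq C\eps^2.
\end{equation}

For $(x',t)\in\mathcal C=B'_{1/2}\times(-1,0]$, let $\eps f_j^+$ and
$\eps f_j^-$ be the largest and smallest heights of $\Sigma_t\cap B_1$ over
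$x'$. Let $\eps(1+f_j)$ be the length of
$K_t\cap(\{x'\}\times[-\eps,\eps])$. Then
$-1\leq f_j^-\leq f_j\leq f_j^+\leq1$. A vertical segment that meets
$\Sigma_t$ twice contains a point of $\Sigma_t$ with $\nu\cdot e\leq0$, so
$|\{f_j^+\neq f_j^-\}|\leq C\eps^2$ by \eqref{excess}. The total variation of
$f_j(\cdot,t)$ is at most $\eps^{-1}\int|\nu-e|\leq C$, and $f_j$ is monotone
in $t$. Along a subsequence, therefore, $f_j$ and $f_j^\pm$ converge in
$L^1(\mathcal C)$ to the same function $f$.

Let $\overline f(X)$ be the supremum of $\limsup f_j^+(X_j)$ over all
sequences $X_j\to X$. Define $\underline f$ from $f_j^-$ in the opposite way.
By \eqref{ambient}, these are respectively a viscosity subsolution and
supersolution of
\begin{equation}\label{heat}
f_t=\sum_{i,k\leq n}a^{ik}(e)f_{ik}.
\end{equation}
Hence they are also distributional sub- and supersolutions.

Fix $X\in\mathcal C$ and $\delta>0$. For small $s$ and large $j$, we have
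$f_j^+<\overline f(X)+\delta$ within parabolic distance $2s$ of $X$. Along a
subsequence, $f_j^+>\overline f(X)-\delta$ at points tending to $X$. Apply
Lemma~\ref{contact}(b) in the direction $-e$, from the plane at height
$\eps(\overline f(X)+\delta)$, and pass to the limit. We find that
$f\geq\overline f(X)-7\delta$ on a fixed fraction of the backward cylinder of
radius $s$ at $X$. Thus $\overline f\leq f$ at parabolic Lebesgue points, and
similarly $f\leq\underline f$ there.

Since $\underline f\leq\overline f$, the three functions agree almost
everywhere. So $f$ solves \eqref{heat} and is smooth up to time zero. The
preceding argument now applies at every point of $\mathcal C$, and shows that
$f_j^\pm\to f$ locally uniformly. In particular $f(0,0)=0$, and
$|f-Df(0,0)\cdot x'|\leq C\theta^2$ on $B'_{\theta}\times[-\theta^2,0]$.
Choosing $C\theta<1/4$ proves the claim.
\end{proof}

Fix a small $\delta_0>0$. The \emph{regularity scale} $r(X)$ of
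$X=(x,t)\in\M$ is the supremum of the radii $R$ such that $B_R(x)\subset W$
and the set $\nu(\M\cap P_R(X))$ has diameter at most $\delta_0$. It is
positive and one-Lipschitz for the parabolic distance.

This scale controls all derivatives. Suppose that $r(0)\geq1$ and $\nu(0)=e$.
For $|t|<1$, a vertical segment in $B_1$ meets $\Sigma_t$ at most once,
because $\partial_{n+1}U<0$ at each intersection. While $\Sigma_t$ meets the
axis in $\{|x_{n+1}|\leq1/4\}$, it is therefore a single graph $f$ over
$\overline{B'_{1/2}}$ with $|Df|\leq2\delta_0$. The functions
$\pm f-8\delta_0|x'|^2$ have no spatial maximum on $\partial B'_{1/2}$. By the
maximum principle for \eqref{graph}, $f(0,t)$ varies by at most $C\delta_0$.
We choose $C\delta_0<1/4$, so that the graphical description holds for all
$|t|<1$. Interior estimates for quasilinear equations with bounded gradient
\cite[Chapter XII]{Li} and Schauder theory bound all derivatives of $f$. After
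scaling,
\begin{equation}\label{derivatives}
|\nabla^k\partial_t^lA|\leq C_{k,l}\,r^{-1-k-2l}.
\end{equation}
In particular, a sequence of flows subconverges smoothly, with one sheet,
near points where the regularity scales stay bounded below.

\section{Planar components}\label{sec-planar}

In this section we show that the rest of a limit cannot be attached to a planar
component along a small set. The two sides of the plane require different
arguments. Throughout, $U_j$ are smooth flows in sets $W_j\supset B_{R_j}$,
where $R_j\to\infty$. We say that an open set lies \emph{eventually} in
$K_t^j$, or in $G_t^j$, if each of its compact subsets does so for large $j$.

\begin{lemma}[Wall separation]\label{wall}
Let $S\subset\Pi$ be closed with $\Hn^{n-1}(S)=0$. Suppose that $K_\tau^j$
converges smoothly to $\{x_{n+1}\leq0\}$ near each point of $\Pi\setminus S$.
Then for every $R$ there is $\delta>0$ such that $B'_R\times(-\delta,0)$ lies
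eventually in $K^j_\tau$, and $B'_R\times(0,\delta)$ lies eventually in
$G^j_{\tau+1}$.
\end{lemma}

\begin{proof}
After a translation and an increase of $R$, we may assume that $\tau=0$ and
$\overline{B'_\varrho}\cap S=\varnothing$ for some $\varrho<R$. Let $\psi$ be
smooth, equal to $(|x'|/\varrho)^{-m}$ outside $B'_\varrho$, and at least one
inside. For $0\leq t\leq1$ put
\[
\phi=\kappa\bigl(\psi(x')-(\varrho/2R)^{mt}\bigr),\qquad
g^\pm=\phi\mp x_{n+1},\qquad Y^\pm=D\Phi(Dg^\pm).
\]
Then $\phi(\cdot,0)\leq0$ outside $B'_\varrho$, and
$\{\phi(\cdot,1)>0\}=B'_{2R}$. Suppose that $m$ is large, and that $\kappa$ is
so small that $\phi\leq1$ and $|D\phi|\leq1$. On
$\{\phi\geq0,\ |x'|\geq\varrho\}$ we then have
\[
\Div Y^\pm\geq c\kappa m^2R^{-2}\psi,\qquad
0\leq\phi_t\leq\kappa m\log(2R/\varrho)\,\psi.
\]
Let $c_*=c_*(\Phi,\Psi)\in(0,1]$ be the constant in \eqref{speed-lower} below.
We fix $m$, and then $\kappa$, so that on this set
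\begin{equation}\label{barrier}
c_*\Div Y^\pm\geq\phi_t+2\sigma
\end{equation}
for some $\sigma>0$. We also take $\kappa$ so small that the assumed
convergence holds near $\overline{B'_\varrho}\times[-\sup\phi,\sup\phi]$. In
the rest of the proof, $C$ may depend on these choices.

Given $\eps>0$, cover $S\cap\overline{B'_{2R}}$ by finitely many open balls
$B_{r_i}(p_i)$ with $p_i\in\Pi$ and $\sum r_i^{n-1}<\eps$. Let
$0\leq\zeta_0\leq1$ vanish on these balls, equal one outside their doubles,
and satisfy $|D\zeta_0|\leq\sum r_i^{-1}\chi_{B_{2r_i}(p_i)}$. By
\eqref{area},
\begin{equation}\label{cutoff}
\int_{\Sigma^j_t}|D\zeta_0|+\int_{\R^{n+1}}|D\zeta_0|\leq C\eps.
\end{equation}
Choose $s\in(0,\eps)$ such that the assumed convergence holds near the compact
set $(\overline{B'_{2R}}\times[-2s,2s])\setminus\bigcup B_{r_i}(p_i)$, and
define
\[
\zeta^\pm=\zeta_0\min\{1,(\pm x_{n+1}/s-1)_+\}.
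\]
For large $j$, on $G_0^j\cap\{g^-(\cdot,1)>0\}$ we have
$|D\zeta^-|\leq|D\zeta_0|$, and $\zeta^-=0$ where $|x'|\leq\varrho$. The same
statements hold for $\zeta^+$ on $K_t^j\cap\{g^+>0\}$ for $0\leq t\leq1$,
because $K_t^j\subset K_0^j$. We now omit the index $j$.

For the lower side, use \eqref{calibration} at time zero with
$g=g^-(\cdot,1)$, $Y=D\Phi(Dg)$, and $\eta=\zeta^-g_+$. Both
$\Phi(\nu)+Y\cdot\nu$ and $(D\Phi(\nu)+Y)\cdot Dg$ are nonnegative. Hence
\eqref{barrier} and \eqref{cutoff} give
$\sigma\int_{G_0}\eta\leq C\eps$. Let $j\to\infty$ and then $\eps\to0$. The
volume of $G_0$ in any compact subset of
$O^-=\{-\phi(\cdot,1)<x_{n+1}<0\}$ tends to zero. By \eqref{one-sided}, so
does the area of $\Sigma_t$, uniformly for $t\leq0$. Lemma~\ref{contact}(a)
shows that $\Sigma_0$ leaves every compact subset of $O^-$. Thus $O^-$ lies
eventually in $K_0$.

For the upper side, write $g=g^+$ and $Y=Y^+$, and take $\eta=\zeta^+g_+^k$
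with $k\geq2$. The first variation formula reads
\begin{align*}
\int_{\Sigma_t}\eta H\,Y\cdot\nu
={}&\int_{\Sigma_t}\eta\bigl(\Phi(\nu)\Div Y-\nu\cdot DY\,D\Phi(\nu)\bigr)\\
&+\int_{\Sigma_t}\bigl(\Phi(\nu)Y-(Y\cdot\nu)D\Phi(\nu)\bigr)\cdot D\eta.
\end{align*}
Let $\vartheta=\min_\pm\bigl|\nu\pm Dg/|Dg|\bigr|$. Since
$DY=D^2\Phi(Dg)D^2g$ and $D^2\Phi(Dg)Dg=0$, we have
$|\nu\cdot DY\,D\Phi(\nu)|\leq C\vartheta$. By \eqref{convexity} and evenness,
\[
\bigl(\Phi(\nu)Y-(Y\cdot\nu)D\Phi(\nu)\bigr)\cdot Dg
\geq\Phi(Dg)\bigl(\Phi(\nu)-|Y\cdot\nu|\bigr)\geq c\vartheta^2.
\]
As $g\leq1$ on the support of $\eta$, the total integrand on the right is at
least $\eta(\Phi(\nu)\Div Y-C\vartheta+ck\vartheta^2)-C|D\zeta_0|$. Mean
convexity gives $V\geq c(\Phi,\Psi)H\,Y\cdot\nu$. For a large $k$ independent
of $\eps$ and $j$, it follows that
\begin{equation}\label{speed-lower}
\int_{\Sigma_t}\eta V\geq\int_{\Sigma_t}\eta\,(c_*\Div Y-\sigma)-C\eps
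\geq(\phi_t+\sigma)\int_{\Sigma_t}\eta-C\eps.
\end{equation}
Here $\phi_t$ depends only on $t$. Since
$\eta_t=-\phi_t\,\zeta^+\partial_{n+1}(g_+^k)$, an integration by parts gives
$\int_{K_t}\eta_t\leq\phi_t\int_{\Sigma_t}\eta+C\eps$. Therefore
\[
\frac d{dt}\int_{K_t}\eta=\int_{K_t}\eta_t-\int_{\Sigma_t}\eta V
\leq-\sigma\int_{\Sigma_t}\eta+C\eps.
\]
The function $\eta(\cdot,0)$ vanishes on $K_0$, so
\[
\int_{K_1}\eta+\sigma\int_0^1\!\!\int_{\Sigma_t}\eta\leq C\eps.
\]
As before, Lemma~\ref{contact}(a) shows that $\Sigma_1$ leaves every compact
subset of $O^+=\{0<x_{n+1}<\phi(\cdot,1)\}$. By the volume bound, $O^+$ lies
eventually in $G_1$. Take $\delta=\inf_{B'_R}\phi(\cdot,1)$.
\end{proof}

\begin{lemma}[Persistence of a slab]\label{slab}
If $\{-\frac14<x_{n+1}<0\}$ lies eventually in $K^j_{-1}$, then it lies
eventually in $K^j_T$ for every $T$.
\end{lemma}

\begin{proof}
Fix $\frac1{16}\leq d<\frac18$ and $\eps>0$, and put
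\[
g=(x_{n+1}+\tfrac18)^2+\psi,\qquad\psi=\eps\exp(Mt)(1+|x'|^2).
\]
For large $j$, the compact set $\{g\leq d^2\}$ lies in the interior of
$K_t^j$ at $t=-1$. At a first contact with $\Sigma_t^j$ we would have $g=d^2$,
$\nu=\pm Dg/|Dg|$, and $\Box g\leq0$. Let $\nu'$ be the horizontal part of
$\nu$. If $\psi\leq d^2/2$, then $|Dg|\geq d$ and
$|\nu'|\leq|D\psi|/d\leq\psi/d$. Otherwise $|\nu'|^2\leq2\psi/d^2$. In both
cases $\tr(aD^2g)\leq C|\nu'|^2+C\psi\leq C\psi$. For a large fixed $M$,
\eqref{ambient} gives $\Box g>0$, so no contact occurs. Let $\eps\to0$ and
$d\to1/8$.
\end{proof}

\section{Maximum sets of limit flows}\label{sec-maximum}

In this section we prove the parabolic counterpart of the maximum-set
compactness in \cite{Ya}. It is stated in terms of a scale that also measures
the distance to other sheets. Fix $\lambda\in(0,1)$, whose value is chosen in
Lemma~\ref{two-point}. For a unit vector $\nu$, write
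$z^\top=z-(z\cdot\nu)\nu$ and
\[
N(z,\nu)=\tfrac12\Bigl(|z\cdot\nu|+
\sqrt{(z\cdot\nu)^2+\lambda^2|z^\top|^2}\Bigr).
\]
Then $\lambda|z|/2\leq N\leq|z|$, and $N=|z|$ when $z$ is parallel to $\nu$.
For $X=(x,t)\in\M$, call $y\in\Sigma_t\setminus\{x\}$ \emph{admissible} if
\begin{equation}\label{admissible}
|(y-x)\cdot\nu(x)|\geq\tfrac18N(y-x,\nu(x)).
\end{equation}
Let $\ell(X)$ be the infimum of $N(y-x,\nu(x))$ over admissible $y$, and put
\[
\rho=\min\{5r,\ell\}.
\]
Points $y\in\Sigma_t$ with $|y-x|\leq r/4$ satisfy
$|(y-x)\cdot\nu(x)|\leq C|y-x|^2/r$. Hence admissible points have
$|y-x|\geq cr$, and
\begin{equation}\label{comparable}
cr\leq\rho\leq5r.
\end{equation}

\begin{proposition}[Maximum-set compactness]\label{compactness}
Let $U_j$ be smooth flows in $W_j\supset B_{R_j}$ with $0\in\Sigma^j_0$,
$\nu_j(0)\to e$, and $\rho_j(0)=1$. Suppose that $R_j\to\infty$,
$\beta_j\to\infty$, and
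\begin{equation}\label{normalized}
w_j:=\Bigl(\frac{v_j}{v_j(0)}\Bigr)^{\beta_j}\leq(1+R_j^{-1})\rho_j
\qquad\text{on }\M_j\cap P_{R_j}(0).
\end{equation}
Then a subsequence converges smoothly, with one sheet, to the static plane
$\Pi\times\R$ on compact subsets of $\{|x_{n+1}|<\frac14\}\times\R$.
\end{proposition}

\begin{proof}
By \eqref{comparable}, $1/5\leq r_j(0)\leq C$. Pass to a subsequence such that
$\M_j$ converges locally in Hausdorff distance to a closed set $\M$, and $r_j$
converges locally uniformly to a one-Lipschitz function $r$ on $\M$. Near
points where $r>0$, the convergence is smooth and has one sheet. For $X\in\M$,
let $w(X)$ be the supremum of $\limsup w_j(X_j)$ over $X_j\in\M_j$ tending to
$X$. This function is upper semicontinuous, with $w(0)\geq1$ and $w\leq5r$. By
\eqref{jacobi},
\begin{equation}\label{powers}
L_j\log w_j\leq0,\qquad L_jw_j\leq-\beta_jQ_jw_j.
\end{equation}
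Note that the upper bounds for $v_j/v_j(0)$ tend to one on compact sets, and
that its upper limit equals one wherever $w>0$.

\emph{Step 1: if $w(X)>0$, then $\M$ is a static plane in a backward
neighborhood of $X$.} Since $r(X)>0$, we can use graph coordinates on a
cylinder centered at $X$. In these coordinates the operators $L_j$ are
uniformly parabolic, their coefficients converge smoothly, and $w_j\leq M$ for
some $M$. Testing the second inequality in \eqref{powers} with a cutoff
$\zeta\geq0$ shows that $\beta_j\int\zeta Q_jw_j$ is bounded.

Suppose that $A\neq0$ at a point of the cylinder earlier than $X$. Then
$w_j\to0$ in measure near that point. For each $k>0$, the truncation
$\min\{k,\log(M/w_j)\}$ is a nonnegative supersolution. For large $j$ it
equals $k$ on at least half of a fixed small cylinder preceding $X$. The weak
Harnack inequality \cite[Chapter VII]{Li} bounds it below by $ck$ near $X$,
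with $c>0$ independent of $j$ and $k$. Thus $w(X)\leq M\exp(-ck)$ for all $k$,
a contradiction. Hence $A=0$, and so $V=0$, before the time of $X$.

\emph{Step 2: the planar component has a small singular set.} Define $h$ on
$\Pi\times\R$ by $h=\log w$ at points of $\M$ where $w>0$ and $\nu=e$, and by
$h=-\infty$ elsewhere. Since $w\leq5r$, the function $h$ is upper
semicontinuous and
\begin{equation}\label{log-growth}
h(0,0)\geq0,\qquad h(x',t)\leq C+\log(1+|x'|+|t|^{1/2}).
\end{equation}

Each truncation $\max\{h,-k\}$ is a viscosity subsolution of \eqref{heat}.
Indeed, let $\psi$ touch it strictly from above at $X=(x',t_X)$. If its value
there is $-k$, then $\psi$ has a local minimum and there is nothing to prove.
Otherwise, Step~1 gives $h=\log w$ near $X$ for $t\leq t_X$, in graph
coordinates over $\Pi$. For large $M$ and a subsequence of $j$, the function
$\log w_j-\psi-M(t-t_X)_+^3$ then has a local maximum close to $X$. At that
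point $L_j\psi\leq0$. Let $j\to\infty$ and then $M\to\infty$. By Step~1, the
limiting operator at $X$ is that of \eqref{heat}, which proves the assertion.

Let $\Gamma$ be the heat kernel of \eqref{heat}. Comparison for the
truncations, followed by $k\to\infty$, gives the mean-value inequality
\begin{equation}\label{mean-value}
0\leq h(0,0)\leq\int_\Pi\Gamma(x',-t)\,h(x',t)\,dx'\qquad(t<0).
\end{equation}
So $h$ is finite almost everywhere in $\{t<0\}$. Consequently
$\Pi\times(-\infty,0]\subset\M$, and $\nu=e$ at every point of this set where
$r>0$. For $t<0$ let $S_t=\{x'\in\Pi:r(x',t)=0\}$. Then $h(\cdot,t)=-\infty$
on $S_t$.

On a bounded cylinder in $\{t<0\}$, choose $M\geq\sup h$ and put
$q_k=\min\{1,(M-h)/k\}$. These are supersolutions of \eqref{heat} with values
in $[0,1]$. They tend to zero almost everywhere, and $q_k(\cdot,t)=1$ near
$S_t$. The heat operator applied to $q_k-q_k^2/2$ is at least $c|Dq_k|^2$, as
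one sees by mollification. Hence, for each cutoff $\zeta\geq0$,
\[
\iint\zeta|Dq_k|^2\leq C(\zeta)\iint_{\operatorname{spt}\zeta}q_k
\longrightarrow0.
\]
Along a subsequence, $q_k(\cdot,t)\to0$ in $W^{1,2}_{\mathrm{loc}}$ for almost
every $t$. Thus $S_t$ has zero $p$-capacity for $1<p<2$, and
\begin{equation}\label{thin}
\Hn^{n-1}(S_t)=0\qquad\text{for almost every }t<0
\end{equation}
by \cite[Section 4.7]{EG}.

\emph{Step 3: the plane is regular at negative times.} Given $t<0$, choose
$\tau_1<t-1$ and $\tau_2\in(t,0)$ at which \eqref{thin} holds. Apply
Lemma~\ref{wall} at $\tau_1$ for the upper side and at $\tau_2$ for the lower
side. Since the flows are monotone, they are $o(1)$-flat during
$[\tau_1+1,\tau_2]$ in a small ball about any given point of $\Pi$.
Lemma~\ref{flatness} shows that $r>0$ on $\Pi\times(-\infty,0)$. Near this
set, $\M_j$ is thus a single sheet converging smoothly to the plane.

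\emph{Step 4: no other sheet comes within distance $1/4$.} Suppose that
$(y,t_1)\in\M$ with $t_1<0$ and $0<|y_{n+1}|<1/4$. Choose $\kappa$ with
$4|y_{n+1}|<\kappa<1$, and let
\[
m(R)=\sup\bigl\{(h-\log\kappa)_+:\ |x'-y'|<R,\ t_1-R^2<t<0\bigr\}.
\]
Fix $R$ with $R^2\geq1+|t_1|$. By Step~3, a horizontal plane close to $\Pi$,
on the same side as $y$, misses $\M_j$ over
$\overline{B'_{2R}}(y')\times[t_1-4R^2,t_1/2]$ for large $j$. Apply
Lemma~\ref{contact}(b) from this plane, at points of $\M_j$ tending to
$(y,t_1)$. We obtain a set of $(x',t)$ of measure at least $cR^{n+2}$ over
which $\Sigma_t^j$ has a point beyond that plane, at distance at most
$4|y_{n+1}|+o(1)$ from $\Pi$. This point is admissible for the point of the
nearly planar sheet over $(x',t)$. By \eqref{normalized}, $w_j<\kappa$ at the
latter point when $j$ is large.

The subsolution $(\log w_j-\log\kappa)_+$ on the sheet therefore vanishes on a
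set of measure at least $cR^{n+2}$. For a small fixed $\theta>0$, half of this
measure lies in $\{t\leq t_1-2\theta^2R^2\}$. The coefficients of $L_j$
converge to those of \eqref{heat} on compact subsets of $\{t<0\}$. Applying
the weak Harnack inequality up to any negative time, and letting
$j\to\infty$, we obtain
\[
m(\theta R)\leq(1-c)\,m(3R),
\]
with $c>0$ independent of $R$. By \eqref{log-growth}, $m(R)=O(\log R)$, so
iteration forces $m\equiv0$. Then $h\leq\log\kappa<0$ at all negative times,
contrary to \eqref{mean-value}.

We have shown that $\M$ has no points with $0<|x_{n+1}|<1/4$ and $t<0$. Thus
the lower slab lies eventually in $K^j_{-1}$ and the upper slab in
$G^j_{-1}$. Lemma~\ref{slab} and monotonicity extend both statements to all
later times. Lemma~\ref{flatness} completes the proof.
\end{proof}

\section{The curvature estimate}\label{sec-curvature}

In this section we bound the regularity scale below by a power of $v$ and
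deduce Theorem~\ref{main}. We minimize a weighted version of $\rho v^{-\beta}$.
Proposition~\ref{compactness} will show that a very small minimum is realized
by two distinct sheets, and the next lemma rules this out.

\begin{lemma}[Two-point comparison]\label{two-point}
There are $\lambda\in(0,1)$ and $\beta_0$, depending only on $n,\Phi,\Psi$,
with the following property. For a smooth flow, $\beta\geq\beta_0$, and a
vector $\omega$ with $|\omega|\leq1$, the function
\[
F(x,y,t)=\log N(y-x,\nu(x))-\beta\log v(x)+t+\omega\cdot x
\qquad(x,y\in\Sigma_t,\ x\neq y)
\]
has no local minimum at which $y$ is admissible.
\end{lemma}

\begin{proof}
Suppose that it has one. Write $z=y-x$, $\nu=\nu(x)$, $\tilde\nu=\nu(y)$, and
$\vartheta=\min_\pm|\nu\pm\tilde\nu|$. The quantities $A,b,Q$ are evaluated at
$x$. Let $\xi_k$ and $\tilde\xi_k$ be the columns of $a(\nu)^{1/2}$ and
$a(\tilde\nu)^{1/2}$, which are tangent at $x$ and $y$, respectively. Put
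$z_k=\tilde\xi_k-\xi_k$. Since $a^{1/2}$ is smooth and even on the sphere,
\begin{equation}\label{coupling}
\sum_k|z_k|^2\leq C\vartheta^2,\qquad
\sum_k(\nu\cdot z_k)^2=a(\tilde\nu)[\nu,\nu]\geq c\vartheta^2.
\end{equation}
Using the Hessian on $\Sigma_t\times\Sigma_t$, define at the given point
\[
\mathcal L=\partial_t-\sum_k\nabla^2
\bigl[(\xi_k,\tilde\xi_k),(\xi_k,\tilde\xi_k)\bigr]-b\cdot\nabla_x.
\]
Then $\mathcal LF\leq0$. The operator $\mathcal L$ acts as $L$ on functions of
$(x,t)$ and as $\Box$ on functions of $(y,t)$. In particular
$\mathcal Lz=b$ and $\mathcal L\nu=Q\nu$.

Let $E=\log N$, extended to be zero-homogeneous in $\nu$. It has the form
$E_0(z\cdot\nu,\lambda z^\top)$, where
$E_0(s,\zeta)=\log\frac12(|s|+\sqrt{s^2+|\zeta|^2})$. We have
$N\leq\sqrt{s^2+|\zeta|^2}\leq2N$ and $|s|\geq N/8$. Hence
\[
\partial_s^2E_0=-\frac{|s|}{(s^2+|\zeta|^2)^{3/2}}\leq-\frac1{64N^2},\qquad
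|D^2E_0|\leq\frac C{N^2},
\]
with $C$ independent of $\lambda$. By \eqref{coupling},
$\sum_kE_{zz}[z_k,z_k]\leq(-c+C\lambda)\vartheta^2/N^2$. Fix $\lambda$ so that
$C\lambda\leq c/2$.

Since $\nabla_yF=0$, the vector $E_z$ is parallel to $\tilde\nu$. As
$b\perp\nu$, this gives $|E_z\cdot b|\leq C\vartheta|A|/N$. The chain rule now
yields
\begin{align*}
\mathcal LE&=E_z\cdot b-\sum_kD^2E\bigl[(z_k,A\xi_k),(z_k,A\xi_k)\bigr]\\
&\geq\frac{c\vartheta^2}{N^2}-\frac{C\vartheta|A|}N-C|A|^2\geq-C|A|^2.
\end{align*}
Also $\mathcal L(t+\omega\cdot x)=1-\omega\cdot b\geq\frac12-C|A|^2$. By
\eqref{jacobi}, $\mathcal LF\geq\frac12+(c\beta-C)|A|^2$. This is positive for
large $\beta$, a contradiction.
\end{proof}

We next approximate the level set flow by smooth flows in one more dimension.
Take a smooth even function $J$ with $D^2J>0$ that equals $\Phi^2$ on
$\{\Phi\geq1/2\}$. A regularized maximum of $\Phi^2$ and $\kappa(1+|p|^2)$,
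with $\kappa$ small, will do. The norm $\widehat\Phi$ on $\R^{n+2}$ with unit
ball $\{J(p)+q^2\leq1\}$ is a smooth, even, uniformly elliptic extension of
$\Phi$. Fix also a smooth, positive, even, one-homogeneous extension
$\widehat\Psi$ of $\Psi$. The function
\[
U_\eps(x,x_{n+2})=u_\eps(x)-\eps x_{n+2}
\]
is a smooth flow in $\Omega\times\R$ for $(\widehat\Phi,\widehat\Psi)$ if
\begin{equation}\label{regularized}
-\tr\bigl(a_\eps(Du_\eps)D^2u_\eps\bigr)=1\quad\text{in }\Omega,\qquad
u_\eps=0\quad\text{on }\partial\Omega,
\end{equation}
where $a_\eps(p)$ is the upper left $(n+1)\times(n+1)$ block of
$(\widehat\Psi D^2\widehat\Phi)(p,-\eps)$.

We recall the standard treatment of this problem; compare
\cite[Section 7]{ES}. The matrix $a_\eps$ is positive definite and has trace
at least $c$. Comparison with a paraboloid gives $0\leq u_\eps\leq C$. Since
$H>0$ on $\partial\Omega$, a large multiple of the distance to
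$\partial\Omega$ is a supersolution in a fixed collar, uniformly for small
$\eps$. This bounds the gradient on the boundary, and the maximum principle
gives $|Du_\eps|\leq C(\Omega)$ throughout. The same bounds hold when the
right side is any constant in $[0,1]$. Hence \eqref{regularized} has a
solution in $C^\infty(\overline\Omega)$ \cite[Theorem 13.8]{GT}.

Let $u$ be any uniform limit of $u_\eps$ as $\eps\to0$. By stability and
relabeling of viscosity solutions, $(u-t)_+$, extended by zero, solves the
level set equation. Uniqueness of the level set flow identifies $u$ with the
arrival time. That flow agrees with the classical one while the latter
exists; see \cite{CGG} and \cite[Chapter 4]{Gi} for these facts. Thus there is
$t_0=t_0(\Omega)>0$ such that $u$ is smooth, with $Du\neq0$, on
$\{u\leq3t_0\}$.

We apply the preceding results in $\R^{n+2}$ to $U_\eps$. The functions
$r,\rho,v$ do not depend on $x_{n+2}$, since translation in this variable only
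shifts time.

\begin{proposition}[Power bound for the regularity scale]\label{power}
There is $\beta=\beta(n,\Phi,\Psi)\geq1$ such that, for every $\Omega$ as in
Theorem~\ref{main}, there are $c,\eps_1>0$ with
\begin{equation}\label{power-bound}
r\geq cv^\beta\qquad\text{on }\{u_\eps\geq t_0\},\quad0<\eps\leq\eps_1.
\end{equation}
\end{proposition}

\begin{proof}
Suppose that for each $j\geq1$ the assertion fails with $\beta=j$ for some
domain $\Omega_j$. Fix $j$ for the moment. By \eqref{comparable}, the infimum
of
\[
\mathcal P=\log\rho-j\log v+u_\eps
\]
over $\{u_\eps\geq t_0\}$ tends to $-\infty$ along a sequence $\eps\to0$. As
$v$ is bounded, $\rho$ tends to zero at points where $\mathcal P$ is close to
its infimum.

The set $\{u_\eps\geq t_0\}$ stays a fixed distance from $\partial\Omega_j$.
At such points, therefore, the nearly optimal admissible points $y$ remain in
the interior. They also satisfy $|y-x|\geq cr$, and \eqref{admissible} is a
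closed condition. It follows that $\mathcal P$ attains its infimum at some
point $X$, and that $\ell(X)$ is attained if $\rho(X)=\ell(X)$.

On $\{t_0\leq u_\eps\leq2t_0\}$, the scale $r$ is bounded below independently
of small $\eps$. Indeed, the flow of $u$ is as flat as we wish there at a
small fixed scale, $u_\eps\to u$ uniformly, and Lemma~\ref{flatness} applies.
Hence $u_\eps>2t_0$ at $X$. By the gradient bound, $\mathcal P\geq\mathcal P(X)$
in a ball of fixed radius about $X$. In that ball,
\[
\Bigl(\frac v{v(X)}\Bigr)^j\leq\frac\rho{\rho(X)}
\exp\bigl(u_\eps-u_\eps(X)\bigr).
\]
Move $X$ to the origin and dilate by $1/\rho(X)$. If $\eps=\eps_j$ is small
enough, the rescaled flow satisfies \eqref{normalized} with $\beta_j=R_j=j$.

Now let $j\to\infty$. After a subsequence and a rotation,
Proposition~\ref{compactness} applies. It gives $\liminf r_j(0)\geq1/4$. For
large $j$, then, $5r_j(0)>1$ and so $\ell_j(0)=1$. Let $y_j$ attain this value.
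The points $y_j$ are bounded and satisfy $|y_j\cdot\nu_j(0)|\geq1/8$, so they
do not lie on the nearly planar sheet. Hence
$\liminf|y_j\cdot\nu_j(0)|\geq1/4$, and \eqref{admissible} is strict.

Return to the original scale. All nearby pairs are admissible, and
$u_\eps=t+\eps x_{n+2}$ on the flow. Thus the function $F$ of
Lemma~\ref{two-point}, with $\beta=j$ and $\omega=\eps_je_{n+2}$, satisfies
$F\geq\mathcal P\geq\mathcal P(X)$ at those pairs. Equality holds at the pair
just found. For $j\geq\beta_0$ this contradicts the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Constants may now depend on $\Omega$. A function $\psi$ on a smooth flow,
viewed as a function of position, satisfies
$D\psi=\nabla\psi-v(\partial_t\psi)\nu$. Apply this to $DU_\eps=-\nu/V$. From
\eqref{derivatives}, \eqref{power-bound}, and $v\leq C$ we obtain
\[
|D^2U_\eps|\leq C\Bigl(\frac vr+\frac{v^2}{r^2}+\frac{v^3}{r^3}\Bigr)
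\leq C|DU_\eps|^{3-3\beta}\qquad\text{on }\{u_\eps\geq t_0\}.
\]
Hence $|DU_\eps|^{3\beta-3}DU_\eps$ has a uniformly bounded derivative there.
The inverse of $p\mapsto|p|^{3\beta-3}p$ is H\"older continuous with exponent
$\alpha=1/(3\beta-2)$. So $u_\eps$ is bounded in $C^{1,\alpha}$ on compact
subsets of $\{u>t_0\}$. Since $u$ is smooth on $\{u\leq3t_0\}$, we conclude
that $u\in C^{1,\alpha}(\overline\Omega)$.

On compact subsets of $\{u>t_0\}\setminus Z$, both $v$ and $r$ are bounded
below for small $\eps$. By \eqref{derivatives}, $u_\eps\to u$ smoothly there.
The estimate $|A|\leq C/r\leq CV^\beta$ passes to the limit and gives
\eqref{curvature}. On $\{u\leq3t_0\}$, \eqref{curvature} holds by compactness.
\end{proof}

\section{The singular set}\label{sec-size}

In this section we combine Theorem~\ref{main} with an integral estimate for
the curvature. The estimate carries a weight $v^p$, which is harmless because
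$p>0$ may be arbitrarily small.

\begin{lemma}[Weighted curvature estimate]\label{energy}
For a smooth flow in $W$, $p>0$, and $\zeta\in C_c^\infty(W)$,
\[
\int_\R\int_{\Sigma_t}\zeta^2v^p\bigl(|A|^2+|\nabla\log v|^2\bigr)\,dt
\leq C_p\int_W\bigl(\zeta^2v^{p-1}+v^{p+1}|D\zeta|^2\bigr).
\]
\end{lemma}

\begin{proof}
Let $T=|\nabla DU|$, so that $T^2=v^2|A|^2+|\nabla v|^2$. By the coarea
formula, the left side equals $\int\zeta^2v^{p-1}T^2$. Write $\Psi$ for
$\Psi(DU)$. Differentiate $\Div D\Phi(DU)=-1/\Psi$ in $x_k$, test with
$\zeta^2v^pU_k$, and sum over $k$. The term containing the derivative of $v^p$
is nonnegative, and we obtain
\[
c\int\zeta^2v^{p-1}T^2\leq C\int|\zeta||D\zeta|v^pT
+\int\zeta^2v^p\,DU\cdot D(1/\Psi).
\]
The expression
\[
v^p\,DU\cdot D(1/\Psi)+p^{-1}\Div(v^pDU/\Psi)
\]
is linear in $D^2U$, with coefficients bounded by $C_pv^{p-1}$. By
homogeneity, the coefficients of $U_{\nu\nu}$ in its two terms are $-v^p/\Psi$
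and $v^p/\Psi$. All other entries of $D^2U$ are bounded by $T$, so the
expression is at most $C_pv^{p-1}T$. Integrate the divergence by parts and use
Young's inequality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{size}]
Now let $v=|Du|$ and $\Sigma_t=\{u=t\}\setminus Z$, and allow constants to
depend on $\Omega$. We pass to the limit in the estimates for $U_\eps$. The
convergence is $C^1$ near $Z$, and smooth off $Z$ in $\{u>t_0\}$. By
\eqref{area} and Fatou's lemma, $1/v$ is integrable. Hence $|Z|=0$. Likewise
$\Hn^n(\Sigma_t\cap B_s(x))\leq Cs^n$ for $x\in Z$ and small $s$, and
Lemma~\ref{energy} gives
\begin{equation}\label{finite-energy}
\int_0^\infty\!\!\int_{\Sigma_t}v^p\bigl(|A|^2+|\nabla\log v|^2\bigr)\,dt
<\infty\qquad(p>0).
\end{equation}
By Lemma~\ref{contact}(a) and the coarea formula,
\begin{equation}\label{lower-mass}
\int_{B_s(x)\cap\{|u-u(x)|\leq s^2\}}v\geq cs^{n+2}\qquad(x\in Z).
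\end{equation}
The set $\{v<s^2\}$ contributes at most $Cs^{n+3}$ to this integral. Moreover,
$v\leq Cs^\alpha\leq s^{\alpha/2}$ in $B_s(x)$ for small $s$, by
Theorem~\ref{main}.

Choose a smooth $\chi:\R\to[0,1]$ supported in $[\alpha/4,3]$ and equal to one
on $[\alpha/2,2]$. For small $s$ define
\[
\phi=\chi\Bigl(\frac{\log v}{\log s}\Bigr),\qquad
g=|\nabla\phi|+\phi|A|,\qquad\mathcal E(t)=\int_{\Sigma_t}g^2.
\]
The support of $\phi$ is a compact subset of $\Omega\setminus Z$ on which
$s^3\leq v\leq s^{\alpha/4}$. So \eqref{finite-energy} gives
$\int\mathcal E\,dt\leq C_ps^{-3p}$. Let
\[
E_t=\Bigl\{x\in Z:\int_{\Sigma_t\cap B_s(x)}\phi>c_1s^n\Bigr\}.
\]
If $c_1$ is small, then \eqref{lower-mass} and the upper area bound show that
each $x\in Z$ belongs to $E_t$ for a fixed fraction of the times
$t\in[u(x)-s^2,u(x)+s^2]$.

Fix $\gamma\in(0,1)$, and put $d=n-2+\gamma$ and $\varrho=s^{\alpha/4}$. The
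Euclidean first variation formula, which holds on any smooth hypersurface,
gives \cite[\S18]{Si}
\[
s^{-n}\int_{\Sigma_t\cap B_s(x)}\phi
\leq\varrho^{-n}\int_{\Sigma_t\cap B_\varrho(x)}\phi
+C\int_s^\varrho\tau^{-n}\int_{\Sigma_t\cap B_\tau(x)}g\;d\tau.
\]
On the support of $\phi$ we have $|A|\geq c/v\geq c/\varrho$, so
$\phi\leq C\varrho g$. By Cauchy--Schwarz and the area bound, the right side
is at most
\[
C_\gamma\,\varrho^{\gamma/2}\sup_{s\leq\tau\leq\varrho}
\Bigl(\tau^{-d}\int_{\Sigma_t\cap B_\tau(x)}g^2\Bigr)^{1/2}.
\]
Each $x\in E_t$ is thus the center of a ball $B_\tau(x)$ with
$\tau^d\leq C\varrho^\gamma\int_{\Sigma_t\cap B_\tau(x)}g^2$. The Vitali
covering lemma bounds the Hausdorff content of $E_t$:
\[
\Hn^d_\infty(E_t)\leq C\varrho^\gamma\mathcal E(t).
\]

Let $Z_\sigma=Z\cap\{u=\sigma\}$. By Frostman's lemma, this compact set
carries a measure $\mu$ of mass at least $c\,\Hn^d_\infty(Z_\sigma)$ with
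$\mu(B_\tau(x))\leq\tau^d$ for every ball. Fubini's theorem gives
\[
\Hn^d_\infty(Z_\sigma)\leq Cs^{-2}\int_{\sigma-s^2}^{\sigma+s^2}\mu(E_t)\,dt
\leq C\varrho^\gamma s^{-2}\int_{\sigma-s^2}^{\sigma+s^2}\mathcal E(t)\,dt.
\]
The integral of the right side over $\sigma$ is at most
$C_ps^{\alpha\gamma/4-3p}$. Choose $p<\alpha\gamma/12$ and let $s\to0$. By
Fatou's lemma, $\Hn^d_\infty(Z_\sigma)=0$ for almost every $\sigma$. Letting
$\gamma\to0$ along a sequence proves the theorem.
\end{proof}

\begin{remark}
These results are weaker than White's for Euclidean area, where one may take
$\beta=1$ and the bound at almost every time is $n-3$. Our exponent comes from
compactness and is not effective, and we do not classify the blow-ups. For
$n=2$, Theorem~\ref{size} gives a singular set of dimension zero at almost
every time, but we do not prove that it is empty. Evenness of $\Phi$ and
$\Psi$ is used in an essential way, since Lemma~\ref{two-point} compares
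sheets that may have opposite orientations.
\end{remark}

\begin{thebibliography}{99}
\bibitem{Al} W. K. Allard, \emph{A characterization of the area integrand},
Symposia Mathematica XIV, Academic Press, 1974, 429--444.
\bibitem{An} B. Andrews, \emph{Noncollapsing in mean-convex mean curvature
flow}, Geom. Topol. 16 (2012), 1413--1418.
\bibitem{ADMS} C. A. Antonini, A. De Rosa, M. Morini, and S. Stuvard,
\emph{Elliptic regularization for anisotropic mean curvature flow},
arXiv:2611.27789.
\bibitem{CN} A. Chambolle and M. Novaga, \emph{Anisotropic and crystalline
mean curvature flow of mean-convex sets}, Ann. Sc. Norm. Super. Pisa Cl. Sci.
23 (2022), 623--643.
\bibitem{CGG} Y.-G. Chen, Y. Giga, and S. Goto, \emph{Uniqueness and existence
of viscosity solutions of generalized mean curvature flow equations},
J. Differential Geom. 33 (1991), 749--786.
\bibitem{CM} T. H. Colding and W. P. Minicozzi II, \emph{Differentiability of
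the arrival time}, Comm. Pure Appl. Math. 69 (2016), 2349--2363.
\bibitem{DPM} G. De Philippis and F. Maggi, \emph{Regularity of free
boundaries in anisotropic capillarity problems and the validity of Young's
law}, Arch. Ration. Mech. Anal. 216 (2015), 473--568.
\bibitem{DFT} A. De Rosa, B. Firester, and R. Tsiamis, \emph{Regularity of
varifolds with bounded anisotropic first variation}, arXiv:2609.20459.
\bibitem{EG} L. C. Evans and R. F. Gariepy, \emph{Measure Theory and Fine
Properties of Functions}, CRC Press, 1992.
\bibitem{ES} L. C. Evans and J. Spruck, \emph{Motion of level sets by mean
curvature. I}, J. Differential Geom. 33 (1991), 635--681.
\bibitem{Gi} Y. Giga, \emph{Surface Evolution Equations: A Level Set
Approach}, Birkh\"auser, 2006.
\bibitem{GT} D. Gilbarg and N. S. Trudinger, \emph{Elliptic Partial
Differential Equations of Second Order}, Springer, 2001.
\bibitem{HK} R. Haslhofer and B. Kleiner, \emph{Mean curvature flow of mean
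convex hypersurfaces}, Comm. Pure Appl. Math. 70 (2017), 511--546.
\bibitem{Hu} G. Huisken, \emph{Asymptotic behavior for singularities of the
mean curvature flow}, J. Differential Geom. 31 (1990), 285--299.
\bibitem{IL} H. Ishii and P.-L. Lions, \emph{Viscosity solutions of fully
nonlinear second-order elliptic partial differential equations},
J. Differential Equations 83 (1990), 26--78.
\bibitem{Li} G. M. Lieberman, \emph{Second Order Parabolic Differential
Equations}, World Scientific, 1996.
\bibitem{Mo} F. Morgan, \emph{The cone over the Clifford torus in $\R^4$ is
$\Phi$-minimizing}, Math. Ann. 289 (1991), 341--354.
\bibitem{Sa} O. Savin, \emph{Small perturbation solutions for elliptic
equations}, Comm. Partial Differential Equations 32 (2007), 557--578.
\bibitem{SSA} R. Schoen, L. Simon, and F. J. Almgren, Jr., \emph{Regularity
and singularity estimates on hypersurfaces minimizing parametric elliptic
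variational integrals}, Acta Math. 139 (1977), 217--265.
\bibitem{ShW} W. Sheng and X.-J. Wang, \emph{Singularity profile in the mean
curvature flow}, Methods Appl. Anal. 16 (2009), 139--155.
\bibitem{Si} L. Simon, \emph{Lectures on Geometric Measure Theory}, Australian
National University, 1983.
\bibitem{SW} B. Solomon and B. White, \emph{A strong maximum principle for
varifolds that are stationary with respect to even parametric elliptic
functionals}, Indiana Univ. Math. J. 38 (1989), 683--691.
\bibitem{Wa} Y. Wang, \emph{Small perturbation solutions for parabolic
equations}, Indiana Univ. Math. J. 62 (2013), 671--697.
\bibitem{W1} B. White, \emph{The size of the singular set in mean curvature
flow of mean-convex sets}, J. Amer. Math. Soc. 13 (2000), 665--695.
\bibitem{W2} B. White, \emph{The nature of singularities in mean curvature
flow of mean-convex sets}, J. Amer. Math. Soc. 16 (2003), 123--138.
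\bibitem{W3} B. White, \emph{Subsequent singularities in mean-convex mean
curvature flow}, Calc. Var. Partial Differential Equations 54 (2015),
1457--1468.
\bibitem{Ya} Y. Yang, \emph{A growth gap for anisotropic minimal graphs},
arXiv preprint, September 2026.
\end{thebibliography}

\end{document}
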